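# Free boundary regularity and Darcy's law for stochastic porous media equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free boundary of the porous media equation with linear conservative noise, in every dimension, for all times and for arbitrary non-negative $L^2$ data. Once the stochastic flow of the noise is removed, the time at which the solution reaches a point is shown to be locally Lipschitz and semiconcave. Away from the critical points of this function the free boundary is a $C^{1,\gamma}$ hypersurface, whose motion is exactly the sum of Darcy's law and the noise. The critical set has dimension at most $d-1$, which is optimal. In the plane, almost surely, the moving free boundary has no singularities outside a set of times of dimension less than one. The proof rests on a convexity estimate for an approximate potential, which requires no time derivatives of the coefficients.

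## 1. Introduction

We consider non-negative solutions on a flat torus $\mathbb T^d$ of
$$\mathrm du=\Delta(u^m)\,\mathrm dt-\operatorname{div}(u\circ \mathrm dW),\qquad u(0)=u_0, \tag{sPME}$$
where $m>1$ and the Wiener process $W$ is regular in space. Finite speed of propagation is known for porous media equations with source-type noise [BR, Ge, FiG] and with superlinear conservative noise [GSU]. Sauerbrey and Utley [SU] recently treated (sPME) by measuring the support relative to the stochastic flow
$$\mathrm d\phi_t=\circ\,\mathrm dW(t,\phi_t),\qquad \phi_0=\mathrm{id}.$$
They proved finite speed of propagation and gave nearly matching conditions for a waiting time. They interpret these results as a short-time splitting of the motion of the support into a parabolic and a hyperbolic part.

Taken literally, such a splitting says that boundary points obey the stochastic Darcy law
$$\mathrm dX_t=-\nabla p(t,X_t)\,\mathrm dt+\circ\,\mathrm dW(t,X_t),\qquad p=\tfrac{m}{m-1}u^{m-1}. \tag{1.1}$$
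This makes sense only where the boundary of the support is a hypersurface up to which the pressure $p$ is differentiable. We know of no regularity result of this kind for a stochastic porous media equation. It cannot hold everywhere, because fronts collide and holes close.

Let $T(y)$ be the first time at which $u$ is positive at $\phi_t(y)$. We prove that the following hold almost surely outside the initial support.

(I) $T$ is locally Lipschitz and semiconcave, with a power-law modulus.

(II) Wherever $T$ is not critical, the free boundary is $C^{1,\gamma}$, the pressure is $C^{1,\gamma}$ up to it, and (1.1) holds.

(III) The critical set of $T$ has dimension at most $d-1$. If $d\le2$, the set of times at which singularities occur has dimension less than one.

No flatness, monotonicity or non-degeneracy is assumed, and time need not be small or large.

Section 2 states the results. Section 3 transforms (sPME) into a random PDE and collects basic estimates. Section 4 contains the convexity estimate and the proof of (I). Section 5 treats flat fronts and classifies conical blow-ups, and Section 6 proves (II) and (III). An approximation result is deferred to Appendix A.

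### 1.1. The approximate potential

Along the flow, the density $\rho$ solves a porous media equation with anisotropic coefficients that are less than $\frac12$-Hölder continuous in time. Shifting time by $h$ therefore produces an error much larger than $h$. The classical tools for the free boundary, namely the Aronson–Bénilan estimate and comparison with time translates, are not available.

We work instead with a potential. After zooming in at a free boundary point, we construct a function $w$, close to $\int^t\rho^m$, such that
$$\Delta w=\rho,\qquad \partial_tw=(\Delta w)^m+g,$$
where $g$ is bounded by a power of the scale. The right-hand side is convex in $\Delta w$, so the failure of $w$ to be convex is almost a subsolution of the linearized equation. We make this defect decay by means of an explicit supersolution built from the pressure itself (Lemma 4.2). The time direction is handled by the scaling symmetry, so no coefficient is ever differentiated in time.

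The outcome is that $T$ is concave on small balls, up to an error that is a power of the radius times the *local oscillation* of $T$. The power yields the Lipschitz bound. Because the error is relative, the estimate remains informative where the front is arbitrarily fast, and this yields the sharp dimension bound.

### 1.2. Other related literature

For $W=0$, Caffarelli and Friedman [CF] proved that the free boundary is Hölder continuous, and Lemma 3.3 follows their idea. Further regularity was obtained for large times or under non-degeneracy assumptions in [CVW, CW, DH, Ko], and for equations with drift under a monotonicity assumption in [KZ]. Kienzler, Koch and Vázquez [KKV] showed that flat solutions are smooth. We use their theorem in a Campanato-type iteration. Singularities do occur [AG], possibly at infinitely many times; see the recent preprint [LWZ].

The transformation by the flow goes back to Kunita [Ku] and was combined with De Giorgi–Nash–Moser theory in [ASV]. Convexity of blow-ups is a central idea for obstacle-type problems [Ca, AP]. We also borrow from the concavity maximum principle [Kor] and from the scaling argument of Bénilan and Crandall [BC]. Statement (III) is modelled on the results of Figalli, Ros-Oton and Serra [FRS] for the Stefan problem.

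### 1.3. Notation

We set $q=1/(m-1)$, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $Q_r=(-r,r)\times B_r$. Functions on $\mathbb T^d$ are extended periodically, and $\dim$ denotes Hausdorff dimension. A constant is *universal* if it depends only on $d$ and $m$. Other constants $c,C$ may depend on the realization of the noise and on the compact set under consideration, but never on the scale.

## 2. Rigorous statement of the main results

We assume throughout that
$$u_0\in L^2(\mathbb T^d),\quad u_0\ge0, \tag{A1}$$
$$m\in(1,\infty), \tag{A2}$$
$$W(t,x)=\sum_k\psi_k(x)\beta_k(t),\qquad \psi\in C^5(\mathbb T^d;\ell^2), \tag{A3}$$
where the $\beta_k$ are independent $\mathbb R^d$-valued Brownian motions. This is the setting of [SU], except that (A3) asks for more derivatives.

We denote by $u$ the unique kinetic solution of (sPME) on $[0,\infty)$; see [FG] and [SU, Definition 2.2]. By Proposition 3.1 below, $u$ is almost surely continuous for $t>0$.

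**Definition 2.1.** The *arrival time* is
$$T(y)=\inf\{t>0:\ u(t,\phi_t(y))>0\},$$
and $D=\{y\notin\operatorname{supp}u_0:\ T(y)<\infty\}$. The *moving free boundary* is
$$\Gamma_t=\partial\{u(t)>0\}\setminus\phi_t(\operatorname{supp}u_0).$$
A point $y\in D$ is *regular* if $T$ is $C^1$ near $y$ and $\nabla T(y)\ne0$. The set of all other points of $D$ is denoted by $\Sigma$, and $\Sigma_t=\phi_t(\Sigma\cap\{T=t\})$.

Up to truncation at the time horizon, the parabolic waiting time of a ball $B$ in [SU] equals $\inf_BT$. In the following statements $\gamma\in(0,1)$ is universal.

**Theorem 2.2.** *Almost surely, the following hold.*

(i) *The set $D$ is open. For all $t>0$ we have $\{u(t)>0\}=\phi_t(\{T<t\})$ and $\Gamma_t=\phi_t(D\cap\{T=t\})$.*

(ii) *$T$ is locally Lipschitz in $D$. For every compact $K\subset D$ there is $C$ such that, for $y\in K$ and small $h\in\mathbb R^d$,*
$$T(y+h)+T(y-h)-2T(y)\le C|h|^{\gamma}\operatorname*{osc}_{B_{2|h|}(y)}T. \tag{2.1}$$

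In particular, the left-hand side of (2.1) is at most $C|h|^{1+\gamma}$, so $T$ is locally semiconcave with modulus $Cr^\gamma$. We write $D^+T$ for its superdifferential.

**Theorem 2.3.** *Almost surely, the following hold.*

(i) *$\Sigma=\{y\in D:\ 0\in D^+T(y)\}$.*

(ii) *Let $y$ be regular, $t=T(y)$ and $x=\phi_t(y)$. Then $T$ is $C^{1,\gamma}$ near $y$. Near $x$, the set $\Gamma_t$ is a $C^{1,\gamma}$ hypersurface and $p(t,\cdot)$ is $C^{1,\gamma}$ up to it. Moreover,*
$$\nabla T(y)\cdot (D\phi_t(y))^{-1}\nabla p(t,x)=-1. \tag{2.2}$$
*There is a curve $X_s\in\Gamma_s$, defined for $s$ near $t$, with $X_t=x$ and*
$$X_{s+h}=\phi_{s+h}\circ\phi_s^{-1}\big(X_s-h\nabla p(s,X_s)\big)+O(|h|^{1+\gamma}). \tag{2.3}$$

(iii) *We have $\dim\Sigma\le d-1$ and $\dim\{t:\Sigma_t\neq\emptyset\}\le\frac{d-1}{1+\gamma}$. If $d\ge3$, then $\dim\Sigma_t\le d-2-\gamma$ for almost every $t$.*

Formula (2.3) is the pathwise form of (1.1). One Darcy step followed by one step of the flow reproduces the motion of the boundary, with an error of higher order than the Darcy step.

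**Corollary 2.4.** *Let $d=2$. Almost surely, for all $t>0$ outside a set of dimension at most $1/(1+\gamma)<1$, the set $\Gamma_t$ is an embedded $C^{1,\gamma}$ curve, possibly disconnected or empty, and (2.2) and (2.3) hold at each of its points.*

The bound $\dim\Sigma\le d-1$ is attained. If the $\psi_k$ are constant and $u_0$ depends only on $x_1$ and vanishes on a slab, then two parallel fronts collide along a hyperplane.

We make no claim about the part of the boundary that lies in $\phi_t(\operatorname{supp}u_0)$. That part is still waiting and is only as regular as the initial support. We also do not address regularity beyond $C^{1,\gamma}$.

## 3. Preliminaries on the equation along the stochastic flow

By (A3), almost surely every $\phi_t$ is a $C^3$-diffeomorphism. The spatial derivatives of $\phi$ up to order three are locally Hölder continuous in $(t,y)$, with a fixed exponent $\nu\in(0,1)$; see [Ku, Section 4.6] and [ASV, Theorem 2.6]. Put
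$$J=\det D\phi,\qquad G=(D\phi)^{-1}(D\phi)^{-\top},\qquad a=J^{1-m}G,\qquad b=JG\nabla J^{-m},$$
$$\rho(t,y)=J(t,y)\,u(t,\phi_t(y)),\qquad P=\tfrac m{m-1}\rho^{m-1}.$$
The equation for $\rho$ is
$$\partial_t\rho=\operatorname{div}(a\nabla\rho^m+b\rho^m). \tag{3.1}$$
Where $P>0$ it is equivalent to
$$\mathcal LP=a\nabla P\cdot\nabla P+P\,b'\cdot\nabla P+b''P^2,\qquad \mathcal L:=\partial_t-(m-1)P\,a:D^2, \tag{3.2}$$
with $|b'|+|b''|\le C(|\nabla a|+|b|+|\nabla b|)$.

We use two results from [DGV, Chapter 5, Theorems 15.1 and 16.1], whose structure conditions allow the term $b\rho^m$. They concern continuous non-negative weak solutions of (3.1) with $\lambda^{-1}I\le a\le\lambda I$. The constants $\alpha,c_H,C$ depend only on $d,m,\lambda$.

**(H1)** If $|b|\le c_H$ and $P\le1$ in $(-2,0]\times B_2$, then $\|P\|_{C^\alpha((-1,0]\times B_1)}\le C$.

**(H2)** Let $P(t,y)>0$ and $h=c_Hs^2/P(t,y)$. If the equation holds with $s|b|\le c_H$ in $(t-Ch,t+Ch)\times B_{Cs}(y)$, then $P(t+h,\cdot)\ge P(t,y)/C$ on $B_s(y)$.

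**Proposition 3.1.** *Almost surely, $\rho$ is the locally uniform limit on $(0,\infty)\times\mathbb T^d$ of positive classical solutions $\rho^n$ of (3.1).*

The proof is in Appendix A. It follows that $\rho$ is a continuous weak solution and, by Schauder theory, a classical one where it is positive.

By [SU, Theorem 2.5(i)], almost surely every $y\notin\operatorname{supp}u_0$ has a neighbourhood on which $\rho$ vanishes for a positive time. We fix a realization with all these properties. The rest of the argument is deterministic.

Given a centre $(t_0,y_0)$ with $t_0>0$, scales $r,\tau>0$ and $M=a(t_0,y_0)^{1/2}$, we call
$$(t,y)\mapsto \tau r^{-2}P(t_0+\tau t,\,y_0+rMy)$$
a *rescaling*. If $y_0\in D$ and $t_0=T(y_0)$, we call it a rescaling *at $y_0$*. A rescaling solves (3.1) with coefficients $M^{-1}aM^{-1}$ and $rM^{-1}b$. We denote the rescaled objects again by $P,\rho,T,a,b$.

For centres in a compact set, $L\ge1$ and $(r+\tau)L$ small, the rescaled coefficients satisfy
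$$|a-I|+|\nabla a|+|b|+|\nabla b|\le C\big((r+\tau)L\big)^\nu\qquad\text{in }Q_L. \tag{3.3}$$
In particular, (H1) and (H2) apply to rescalings with universal constants.

**Lemma 3.2.** *There are universal $C_1,c_0>0$, and for every compact set of centres there is $r_0>0$, such that every rescaling has the following properties in the cylinder $\{\tau|t|<r_0,\ r|y|<r_0\}$.*

(i) *For $h>0$ we have $P(t,y)\le C_1\big(P(t+h,y')+|y-y'|^2/h\big)$.*

(ii) *If $P(t_1,\cdot)=0$ on $B_s(y_1)$ and $P\le c_0s^2/h$ on $[t_1,t_1+h]\times B_s(y_1)$, then $P(t_1+h,\cdot)=0$ on $B_{s/2}(y_1)$.*

*Proof.* Both claims are scale invariant, so we may take $r=\tau=1$.

(i) Assume $P(t,y)>0$ and define $s$ by $h=c_Hs^2/P(t,y)$. Since $P$ is locally bounded, $s$ is small if $r_0$ is. If $|y-y'|\ge s$, then $P(t,y)\le c_H|y-y'|^2/h$. Otherwise (H2) applies.

(ii) Fix $y_2\in B_{s/2}(y_1)$ and a small $\varepsilon>0$, and let
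$$\bar P=c\,\frac{|y-y_2|^2+\varepsilon}{t_1+2h-t}.$$
Then $\partial_t\bar P=\bar P/(t_1+2h-t)$, and every other term in (3.2) is at most $Cc$ times this quantity. Hence $\bar P$ is a strict supersolution for a small universal $c$.

With $c_0=c/8$ we have $P<\bar P$ on the parabolic boundary of $[t_1,t_1+h]\times B_{s/2}(y_2)$. The same then holds for the pressures of the $\rho^n$ with $n$ large. These cannot touch $\bar P$ from below at an interior point. Letting $n\to\infty$ and $\varepsilon\to0$ gives $P(t_1+h,y_2)=0$. ∎

Taking $y=y'$ in (i) shows that positivity persists in time. Thus, for $t>0$,
$$P(t,y)>0\iff t>T(y). \tag{3.4}$$
We set $\sigma(y,s)=T(y)-\inf_{B_s(y)}T$.

**Lemma 3.3.** *The set $D$ is open and $T$ is continuous off $\operatorname{supp}u_0$. There is a universal $\beta\in(0,1)$ such that, for compact $K\subset D$, $y\in K$ and $0<s\le R\le r_0(K)$,*
$$cs^2\le\sigma(y,s)\le C(s/R)^\beta\sigma(y,R). \tag{3.5}$$
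*Moreover, if $\tau\ge\sigma(y,R)$ and $0<\delta\le1$, then*
$$P(t,y)\ge c\,\delta^{2/\beta}R^2/\tau\qquad\text{for }T(y)+\delta\tau\le t\le T(y)+r_0. \tag{3.6}$$

*Proof.* We work in the coordinates of a rescaling with $r=\tau=1$. Returning to the original coordinates changes only $c$ and $C$.

Suppose that $T\ge t_1$ on $B_s(y)$ and that $T<t_1+h$ somewhere in $B_{s/2}(y)$. By Lemma 3.2(ii), $P>c_0s^2/h$ at some point of $[t_1,t_1+h]\times B_s(y)$. Lemma 3.2(i) then gives universal $c_2>0$ and $C_2>1$ such that, within the cylinder of that lemma,
$$P(t,y)\ge c_2s^2/h\qquad\text{for }t\ge t_1+C_2h. \tag{3.7}$$

By (3.4), $T$ is upper semicontinuous. Let $y\notin\operatorname{supp}u_0$ and $t_*=\lim_{s\to0}\inf_{B_s(y)}T$, which is positive. If $t_*<\infty$, apply (3.7) with $t_1=t_*-h/2$ and $s$ small. This gives $T(y)\le t_*+C_2h$ for all small $h$. So $T$ is continuous and $D$ is open.

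Now let $t_1=\inf_{B_s(y)}T$. Applying (3.7) with $h\downarrow\sigma(y,s)$ and using that $P$ is bounded gives the lower bound in (3.5). For $h=\sigma(y,s)/C_2$, conclusion (3.7) fails at $t=T(y)$, so its hypothesis fails. Hence $\sigma(y,s/2)\le(1-1/C_2)\,\sigma(y,s)$, and iteration gives the upper bound.

For (3.6), put $h=\delta\tau/C_2$ and $s=c\delta^{1/\beta}R$, with $c$ so small that $\sigma(y,s)\le h/2$. Then apply (3.7) with $t_1=T(y)-h/2$. ∎

## 4. Almost convexity of the potential and the proof of Theorem 2.2

A rescaling at a point of $D$ has $P(0,0)=0$. Lemma 3.2(i) therefore gives
$$P(t,y)\le C_1|y|^2/|t|\qquad\text{for }t<0 \tag{4.1}$$
in the cylinder of that lemma. This bound and (H1) are the only information on the size of $P$ that enters the following estimate.

**Proposition 4.1.** *There are universal $\mu,N_0,N_1>0$ with the following property. Let $K\subset D$ be compact, $\Lambda\ge1$ and $\ell\ge\ell_0(K,\Lambda)$. Consider a rescaling at a point of $K$ with $r+\tau\le\ell^{-N_0}$, and put*
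$$V(t,y)=\int_{-\ell^{N_1}}^t\rho^m(s,y)\,\mathrm ds .$$
*Let $z_\pm=(t_\pm,y_\pm)\in[-\Lambda,0]\times B_\Lambda$ have midpoint $(\bar t,\bar y)$, and let $\ell^{-1/2}\le\delta\le1$. Then, with $C=C(K,\Lambda)$,*
$$V(\bar t-2\delta,\bar y)\le\frac{1+C/\ell}{2}\big(V(z_+)+V(z_-)\big)+C\ell^{-\mu}\delta^{-q}. \tag{4.2}$$

The proof uses the following barrier. We write $H=\langle y\rangle^2/|t|$.

**Lemma 4.2.** *There are universal $N,\eta,\omega_0>0$ and $0<\mu<\min\{q,1\}$ such that*
$$f=P^q-\eta P^NH^{q-N}+\eta^2H^q$$
*satisfies $\eta^2H^q\le f\le CH^q$ wherever (4.1) holds. If in addition $P>0$ and*
$$\langle y\rangle^2\big(|a-I|+|\nabla a|+|b|+|\nabla b|\big)\le\omega_0,$$
*then $\mathcal Lf\ge2\mu f/|t|$.*

*Proof.* Let $A=(m-1)P$, $\chi=P/H$, $X=\nabla\log P$ and $Y=\nabla\log H$. Inner products of $X$ and $Y$ are taken with respect to $a$. By (4.1), $\chi\le C_1|y|^2/\langle y\rangle^2\le C_1$. Together with (3.2) this gives
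$$\frac{\mathcal LP}{P}=(q+O(\omega_0))A|X|^2+\frac{O(\omega_0)}{|t|},\qquad \frac{\mathcal LH}{H}\ge\frac{1-C\chi}{|t|},\qquad \frac{c\chi^2}{|t|}\le A|Y|^2\le\frac{C\chi}{|t|}.$$
For any exponents $j,k$,
$$\frac{\mathcal L(P^jH^k)}{P^jH^k}=j\frac{\mathcal LP}P+k\frac{\mathcal LH}H-A\big(j(j-1)|X|^2+2jk\,X\cdot Y+k(k-1)|Y|^2\big).$$
For small $\omega_0$ we obtain
$$\mathcal LP^q\ge P^q\Big(\frac q2A|X|^2-\frac{C\omega_0}{|t|}\Big),\qquad \mathcal LH^q\ge H^q\,\frac{q-C\chi}{|t|}.$$
For $N>q$, Young's inequality applied to the cross term gives
$$-\frac{\mathcal L(P^NH^{q-N})}{P^NH^{q-N}}\ge-C_NA|X|^2+\frac{N-q}{|t|}\big(1-C\chi+c(N-q)\chi^2\big)-\frac{CN\omega_0}{|t|}.$$
Fix $N\ge q+4$ so large that the bracket is at least $\frac12$ for all $\chi$. For small $\omega_0$, the right-hand side is then at least $-C_NA|X|^2+1/|t|$.

We have $P^NH^{q-N}=\chi^NH^q\le C_1^{N-q}P^q$. For small $\eta$, this proves the bounds on $f$ and shows that the terms containing $|X|^2$ have a non-negative sum. Therefore
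$$\mathcal Lf\ge\frac{H^q}{|t|}\big(\eta\chi^N+\eta^2(q-C\chi)-C\omega_0\big).$$
If $C\chi\le q/2$, the first two terms in the bracket add up to at least $q\eta^2/2$. If $C\chi>q/2$, then $\chi^N$ is bounded below, and the same is true once $\eta$ is small. It remains to take $\omega_0\ll\eta^2$. ∎

*Proof of Proposition 4.1.* By (4.1) we can fix a universal $N_2\ge q$ such that
$$f_1=\langle y\rangle^{2q+4}|t|^{-N_2}$$
satisfies $\mathcal Lf_1\ge0$. Put $L=\ell^{N_2+1}$ and $\varepsilon=\ell^{-q-2}$. We choose $N_1$ below, and then $N_0$. By (3.3), a large $N_0$ makes $a-I$, $\nabla a$, $b$ and $\nabla b$ smaller than any prescribed power of $1/\ell$ on all cylinders that occur.

*Step 1: the potential.* Write (3.1) as
$$\partial_t\rho=\Delta\rho^m+\operatorname{div}\operatorname{div}\big((a-I)\rho^m\big)+\operatorname{div}\big((b-\operatorname{div}a)\rho^m\big).$$
Let $\zeta$ be a cut-off function equal to one on $B_{8L}$ and supported in $B_{9L}$, and let $E$ be the fundamental solution of $\Delta$. Define
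$$g=E*\Big[\operatorname{div}\operatorname{div}\big(\zeta(a-I)\rho^m\big)+\operatorname{div}\big(\zeta(b-\operatorname{div}a)\rho^m\big)\Big],$$
$$w(t)=E*\big(\zeta\rho(-\ell^{N_1})\big)+\int_{-\ell^{N_1}}^t(\rho^m+g)\,\mathrm ds .$$
On $[-\ell^{N_1},-1/\ell]\times B_{8L}$ we then have
$$\Delta w=\rho,\qquad \partial_tw=\rho^m+g. \tag{4.3}$$

By (4.1), the first term of $w$ is $O(L^{3+2q}\ell^{-qN_1})$. We fix $N_1$ so that it is at most $\varepsilon/2$. By (4.1) and (H1), the Hölder norm of $\rho^m$ on the support of $\zeta$ is bounded by a universal power of $\ell$ in this time range. The Hölder estimate for singular integrals shows that $g$ is continuous and that, for large $N_0$,
$$|g|+|w-V|\le\varepsilon. \tag{4.4}$$

Now let $-\ell\le t\le-1/\ell$, so that $\varepsilon\le H^q$. Since $qm=q+1$, (4.1) gives $0\le V\le C\langle y\rangle^2H^q$. We apply (H1) and Schauder estimates to $\Delta w=\rho$ on the balls $B_{\langle y\rangle}(y)$ and obtain
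$$|w|\le C\langle y\rangle^2H^q,\qquad|D^2w|\le CH^q\qquad\text{for }|y|\le3L. \tag{4.5}$$
Since $w+\varepsilon\ge0$, Taylor's formula with a step of length $c((w+\varepsilon)/H^q)^{1/2}$ yields
$$|\nabla w|^2\le C(w+\varepsilon)H^q\qquad\text{for }|y|\le L. \tag{4.6}$$

*Step 2: the convexity defect.* Put $t_1=\bar t-2\delta$ and $\xi=(y_+-y_-)/2$. Define $s$ and $\lambda_\pm$ by
$$s=\frac{q(t_+-t_-)}{2(t_1+\ell)}=O(1/\ell),\qquad \lambda_\pm^q=1\pm s+s^2 .$$
Let $\theta_\pm(t)=-\ell+\lambda_\pm(t+\ell)$. Since $\lambda_\pm=1\pm s/q+O(s^2)$,
$$\theta_\pm(t_1)=t_\pm-2\delta+O(1/\ell)\le t_\pm-\delta .$$
On $\mathcal Z=[-\ell,t_1]\times\overline{B_L}$ define
$$w_\pm(t,y)=\lambda_\pm^q\,w(\theta_\pm(t),y\pm\xi),\qquad v=w-\tfrac12(w_++w_-).$$
By (4.3) and (4.4), $\Delta w_\pm\ge0$ and $\partial_tw_\pm=(\Delta w_\pm)^m+O(\varepsilon)$. The convexity of $x\mapsto x^m$ gives
$$\partial_tv\le m\rho^{m-1}\Delta v+C\varepsilon=(m-1)P\Delta v+C\varepsilon.$$
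By (4.5), replacing $\Delta v$ with $a:D^2v$ costs at most $\varepsilon$ if $N_0$ is large. Hence
$$\mathcal Lv\le C\varepsilon\qquad\text{in }\mathcal Z. \tag{4.7}$$

We need three further bounds on $v$.

* At $t=-\ell$ we have $\theta_\pm=-\ell$. Then (4.5) and (4.6) give $v=-s^2w-s\,\xi\cdot\nabla w+O(H^q)\le CH^q$.
* For $|y|=L$ we have $v\le w+C\varepsilon\le CL^2H^q$.
* Where $P=0$ we have $V=0$ by (3.4), and so $v\le C\varepsilon$.

*Step 3: comparison.* Let
$$F=C_*\big(\ell^{-\mu}|t|^\mu f+\ell^{-N_2-2}f_1\big).$$
For large $C_*$, the first summand dominates $v$ at $t=-\ell$, and the second dominates $v$ for $|y|=L$. We also have $F\ge c\ell^{-q}$, so $v<F$ where $P=0$. Where $P>0$, Lemma 4.2 gives
$$\mathcal LF\ge C_*\mu\,\ell^{-\mu}|t|^{\mu-1}f\ge c\,\ell^{-q-1}.$$
For large $\ell$ this exceeds the right-hand side of (4.7). Thus $v-F$ cannot have a positive maximum on $\mathcal Z$, and
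$$v(t_1,\bar y)\le F(t_1,\bar y)\le C\ell^{-\mu}\delta^{-q}.$$
Since $V$ is non-decreasing in time, this and (4.4) prove (4.2). ∎

*Proof of Theorem 2.2.* Part (i) follows from (3.4), the continuity of $T$, and the fact that $T$ has no local minimum in $D$, by (3.5).

For (ii), let $y\in K$, $R=|h|$ and $\tau=\operatorname{osc}_{B_{2R}(y)}T$. By (3.5), $0<\tau\le CR^\beta$. Rescale, with $r=R$ and this $\tau$, at a maximum point of $T$ on $\overline{B_{2R}(y)}$. The points $y\pm h$ and $y$ become points $y_\pm$ and $\bar y$ in a fixed ball $B_\Lambda$, with arrival times in $[-1,0]$.

Apply Proposition 4.1 with $\ell=(R+\tau)^{-1/N_0}$ and $t_\pm=T(y_\pm)$. Since $V(z_\pm)=0$,
$$V(\bar t-2\delta,\bar y)\le C\ell^{-\mu}\delta^{-q}.$$
If $T(\bar y)\le\bar t-4\delta$, then (3.6) gives
$$V(\bar t-2\delta,\bar y)\ge c\,\delta^{1+2(q+1)/\beta}.$$
These two bounds are incompatible when $\delta$ is a sufficiently small universal power of $1/\ell$ and $\ell$ is large. Hence $\bar t-T(\bar y)\le4\delta$, which is (2.1) in the original variables.

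It remains to prove the Lipschitz bound. Suppose that $T\in C^{\beta'}_{\rm loc}(D)$, which is true for $\beta'=\beta$. After decreasing $\beta'$ slightly, we may assume $\beta'+\gamma\neq1$. By (2.1),
$$T(y+h)-T(y)\ge\tfrac12\big(T(y+2h)-T(y)\big)-C|h|^{\beta'+\gamma}.$$
Iterating up to a fixed scale gives $T(y+h)-T(y)\ge-C|h|^{\min\{1,\beta'+\gamma\}}$. Exchanging $y$ and $y+h$ gives the opposite bound. After finitely many such improvements, $T$ is locally Lipschitz. ∎

## 5. Flat fronts and conical blow-ups

For $\xi\ne0$ let $\pi_\xi(t,y)=|\xi|^2t+\xi\cdot y$. Then $(\pi_\xi)_+$ is the pressure of a travelling wave of $\partial_t\rho=\Delta\rho^m$. We call $P$ *$\varepsilon$-flat with slope $\xi$* if
$$(\pi_\xi-\varepsilon)_+\le P\le(\pi_\xi+\varepsilon)_+\qquad\text{in }Q_1 .$$

We use the following result, [KKV, Theorem 1]. Let $\bar P$ be the pressure of a continuous weak solution of $\partial_t\rho=\Delta\rho^m$. Suppose that the two inequalities above hold for $\bar P$ in $(-1,0]\times B_1$, with $|\xi|=1$ and $\varepsilon$ below a universal constant. Then in $(-\frac12,0]\times B_{1/2}$ the free boundary is smooth and $\bar P$ is smooth up to it. Moreover, $\partial_t(\bar P-\pi_\xi)$, $\nabla(\bar P-\pi_\xi)$ and each derivative of the latter are $O(\varepsilon)$ in $\{\bar P>0\}$.

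The equation then gives $\partial_t^2\bar P=O(\varepsilon)$ as well. By scaling and translation, the same conclusions hold in a fixed cylinder $Q_{c_1}$ if $\bar P$ is trapped in this way in $Q_{3/4}$ and $\frac12\le|\xi|\le2$.

**Lemma 5.1.** *There are universal $\theta,\varepsilon_0,\kappa,C>0$ with the following property. Let $P$ be a rescaling at a point of $D$, with $r+\tau$ small and with*
$$|a-I|+|\nabla a|+|b|+|\nabla b|\le\omega\le\varepsilon_0\qquad\text{in }Q_1 .$$
*Suppose that $P$ is $\varepsilon$-flat with slope $\xi$, where $\varepsilon\le\varepsilon_0$ and $\frac12\le|\xi|\le2$. Then $\theta^{-1}P(\theta\,\cdot)$ is $(\varepsilon/2+C\omega^\kappa)$-flat with a slope $\xi'$ such that $|\xi'-\xi|\le C\varepsilon$.*

*Proof. Step 1: freezing the coefficients.* Let $\bar\rho^n$ solve $\partial_t\rho=\Delta\rho^m$ in $Q_{3/4}$, with the same positive parabolic boundary values as $\rho^n$. Testing (3.1) with $\rho^m$ times a cut-off bounds $\nabla(\rho^n)^m$ in $L^2(Q_{3/4})$. Hence
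$$F=(a-I)\nabla(\rho^n)^m+b(\rho^n)^m$$
satisfies $\|F\|_{L^2(Q_{3/4})}\le C\omega$. Let $\Psi(t)\in H_0^1(B_{3/4})$ solve $-\Delta\Psi=\rho^n-\bar\rho^n$. Then
$$\frac12\frac{\mathrm d}{\mathrm dt}\int|\nabla\Psi|^2+\int(\rho^n-\bar\rho^n)\big((\rho^n)^m-(\bar\rho^n)^m\big)=-\int F\cdot\nabla\Psi .$$
By Gronwall's lemma, $\iint|\rho^n-\bar\rho^n|^{m+1}\le C\omega^2$.

By (H1), a subsequence of $\bar\rho^n$ converges locally uniformly to a solution with pressure $\bar P$. Interpolation with the Hölder bounds gives a universal $\kappa\in(0,1)$ with
$$|P-\bar P|\le C\omega^{2\kappa}\qquad\text{in }Q_{1/2}. \tag{5.1}$$

The comparison principle gives $(\pi_\xi-\varepsilon)_+\le\bar P\le(\pi_\xi+\varepsilon)_+$ in $Q_{3/4}$. For the upper bound, compare $\bar\rho^n$ with the positive travelling waves with pressure $h_\delta(\pi_\xi+\varepsilon')$, where $\varepsilon'>\varepsilon$ and
$$h_\delta'=1-(\delta/h_\delta)^q,\qquad h_\delta(0)=2\delta .$$
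These profiles satisfy $h_\delta(s)\to s_+$ locally uniformly as $\delta\to0$.

*Step 2: expansion of $\bar P$.* By [KKV], the free boundary of $\bar P$ in $Q_{c_1}$ is a smooth graph over the $y$-variables with bounded slope. It contains a point $(t',0)$ with $|t'|\le C\varepsilon$. Let $\bar\pi$ be the first-order Taylor polynomial of $\bar P$ there.

By the equation, $\bar\pi-\pi_{\xi'}$ is constant for some $\xi'$, and $|\xi'-\xi|+|\bar\pi(0)|\le C\varepsilon$. If $\varepsilon\ll\theta\ll c_1$, Taylor's formula gives
$$(\bar\pi-C\varepsilon\theta^2)_+\le\bar P\le(\bar\pi+C\varepsilon\theta^2)_+\qquad\text{in }Q_{2\theta}. \tag{5.2}$$

*Step 3: return to $P$.* Let $s=C'\omega^\kappa$ with $C'$ large. We have $s\le\theta$ if $\varepsilon_0$ is small. Suppose that $(t,y)\in Q_\theta$ and $\bar\pi(t,y)+C\varepsilon\theta^2\le-3s$.

By (5.2), $\bar P=0$ on $[t-\theta,t]\times B_s(y)$. By (5.1), $P\le c_0s^2/\theta$ there. On $\{t-\theta\}\times B_s(y)$ we have
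$$\pi_\xi\le-\theta|\xi'|^2+C\varepsilon\le-\varepsilon,$$
so $P=0$ on this set. Lemma 3.2(ii) gives $P(t,y)=0$.

Combining this with (5.1) and (5.2), we get
$$(\bar\pi-\eta)_+\le P\le(\bar\pi+\eta)_+\quad\text{in }Q_\theta,\qquad \eta=C\varepsilon\theta^2+4s.$$
The origin is a free boundary point of $P$, so $|\bar\pi(0)|\le\eta$. Thus $\theta^{-1}P(\theta\,\cdot)$ is $2\eta/\theta$-flat with slope $\xi'$. Fix $\theta$ with $2C\theta\le\frac12$, and then fix $\varepsilon_0$. ∎

**Proposition 5.2.** *There is a universal $\varepsilon_1>0$ with the following property. Let $K\subset D$ be compact. Suppose that a rescaling at $y_0\in K$, with $r+\tau\le r_1(K)$, is $\varepsilon_1$-flat with a slope of unit length. Then $T$ is $C^{1,\gamma}$ near $y_0$, and $P$ is $C^{1,\gamma}$ in $(t,y)$ up to the free boundary near $(T(y_0),y_0)$. On this part of the free boundary,*
$$\nabla T\cdot a\nabla P=-1. \tag{5.3}$$
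*In particular, $y_0$ is regular.*

*Proof.* At every $y_1$ near $y_0$, the rescaling with parameters $r/2$ and $\tau/2$ is $C\varepsilon_1$-flat. We apply Lemma 5.1 to it repeatedly. By (3.3), at the $k$-th step we may take
$$\omega_k=C\big((r+\tau)\theta^k\big)^\nu,\qquad \varepsilon_{k+1}=\varepsilon_k/2+C\omega_k^\kappa .$$
Thus $\varepsilon_k\le C\theta^{k\gamma}$ for a universal $\gamma>0$. The sum of the $\varepsilon_k$ is small if $\varepsilon_1$ and $r_1$ are, so the slopes remain admissible and converge.

Now work in the coordinates of the given rescaling. We have shown that at every free boundary point $z_1$ near the origin there is $\xi_1$, with $|\xi_1|$ close to one, such that
$$\big(\pi_1-C|z-z_1|^{1+\gamma}\big)_+\le P(z)\le\big(\pi_1+C|z-z_1|^{1+\gamma}\big)_+, \tag{5.4}$$
where
$$\pi_1(t,y)=(a(z_1)\xi_1\cdot\xi_1)(t-t_1)+\xi_1\cdot(y-y_1).$$
Comparing (5.4) at two base points shows that $\xi_1$ is a $C^\gamma$ function of $z_1$. It follows that $T\in C^{1,\gamma}$ and
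$$\nabla T(y_1)=-\xi_1/(a(z_1)\xi_1\cdot\xi_1).$$

Let $z=z_1+(\delta,0)$ with $\delta>0$ small. By (5.4), the function $\delta^{-1}P(z+c\delta\,\cdot)$ lies between two positive constants in $Q_1$ and is within $C\delta^\gamma$ of an affine function. It solves a uniformly parabolic equation with Hölder coefficients. Interior Schauder estimates and interpolation give, after decreasing $\gamma$,
$$|\nabla_{t,y}(P-\pi_1)(z)|\le C\delta^\gamma,\qquad [\nabla_{t,y}P]_{C^\gamma(z+Q_{c\delta/2})}\le C.$$
Hence $P$ is $C^{1,\gamma}$ up to the free boundary, and $\nabla P(z_1)=\xi_1$. This proves (5.3), which is invariant under rescaling. ∎

**Lemma 5.3.** *Let $P_j$ be rescalings at points $y_j\to y_*\in D$, with $r_j,\tau_j\to0$. Suppose that their arrival times converge locally uniformly on $\mathbb R^d$ to a function $\hat T$ with $\sup\hat T=\infty$. Then a subsequence of $P_j$ converges locally uniformly on $\mathbb R^{1+d}$ to the pressure $\hat P$ of a solution of $\partial_t\hat\rho=\Delta\hat\rho^m$. We have $\{\hat P>0\}=\{t>\hat T(y)\}$, and*
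$$\hat V(t,y)=\int_{-\infty}^t\hat\rho^m(s,y)\,\mathrm ds$$
*is convex in $(t,y)$ and satisfies $\Delta\hat V=\hat\rho$.*

*Proof.* Lemma 3.2(i), applied with points $y'$ at which $\hat T$ is large, bounds $P_j$ locally. Then (H1) gives compactness, and (3.3) identifies the limit equation. The positivity set is determined by (3.4) and (3.6). Integrating the equation in time gives $\Delta\hat V=\hat\rho$.

Fix $y'$ and recentre the rescalings at the corresponding free boundary points. In (4.2), let $j\to\infty$, then $\ell\to\infty$, and then $\delta\to0$. This shows that the continuous function $\hat V$ is midpoint convex on $\{t<\hat T(y')\}$. Since $\sup\hat T=\infty$, it is convex everywhere. ∎

We call $\hat P$ a *blow-up*. The next result shows that a front with finite speed cannot have a corner.

**Proposition 5.4.** *Let $y_j\to y_*\in D$ and $r_j,\tau_j\to0$. Suppose that*
$$\big(T(y_j+r_j\,\cdot)-T(y_j)\big)/\tau_j$$
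*converges locally uniformly on $\mathbb R^d$ to a concave, positively one-homogeneous function that is positive somewhere. Then Proposition 5.2 applies at $y_j$ for all large $j$.*

*Proof.* It suffices to argue along subsequences. Let $\hat P$ be a blow-up given by Lemma 5.3. Its arrival time $\hat T$ is concave, one-homogeneous and positive somewhere.

We show that $\hat P=(\pi_\xi)_+$ for some $\xi\neq0$. After multiplying $\tau_j$ by a constant we may then assume $|\xi|=1$. The locally uniform convergence of the pressures and of the arrival times gives $\varepsilon_1$-flatness for large $j$, as required.

*Step 1: $\hat T$ is linear.* In this case the zero set of the convex function $\hat V\ge0$ is a half-space. So $\hat V$, and with it $\hat\rho$, depends only on $t-\hat T(y)$. Integrating the resulting ordinary differential equation from the vacuum region gives $\hat P=(\pi_\xi)_+$.

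*Step 2: the general case.* Let $y_1$ be a point of differentiability of $\hat T$ with $\hat T(y_1)>0$. Put $e=(\hat T(y_1),y_1)$ and $z_1=\lambda e$ for some $\lambda>0$.

The arrival times of $s^{-1}\hat P(z_1+s\,\cdot)$ converge to a non-zero linear function as $s\to0$. By a diagonal argument and Lemma 5.3, these functions converge along a subsequence to a blow-up, which is a travelling wave by Step 1. So $\hat P$ is flat near $z_1$. By [KKV], there is a ball $\mathcal B\subset\mathbb R^{1+d}$ with centre $z_1$ and radius $R$ such that
$$c\le|\nabla\hat P|\le C\qquad\text{in }\overline{\mathcal B}\cap\{\hat P>0\}.$$

The convex function $\hat V\ge0$ vanishes on the ray $\mathbb R_+e$, so $\partial_e\hat V\le0$. In $\{\hat P>0\}$, the function $\hat V$ is smooth and solves $\partial_t\hat V=(\Delta\hat V)^m$. Hence $\partial_e\hat V$ and $\partial_t\hat V>0$ solve the linearized equation, and $\varphi=-\partial_e\hat V/\partial_t\hat V\ge0$ satisfies
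$$\mathcal M\varphi=0,\qquad\mathcal M=\partial_t-(m-1)\hat P\Delta-2m\nabla\hat P\cdot\nabla .$$
Direct computation gives
$$\mathcal M\hat P=-(2m-1)|\nabla\hat P|^2,\qquad \mathcal M(1/\hat P)=|\nabla\hat P|^2/\hat P^2\ge0 .$$

We claim that $\varphi$ has a zero in $\overline{\mathcal B}\cap\{\hat P>0\}$. Suppose not. For large $N$, the function
$$\underline\varphi=N\hat P+R^2/2-|z-z_1|^2$$
satisfies $\mathcal M\underline\varphi<0$ in $\Omega=\mathcal B\cap\{0<\hat P<R^2/(2N)\}$, and $\underline\varphi\le0$ on $\partial\mathcal B\cap\overline\Omega$. On the compact set $\overline{\mathcal B}\cap\{\hat P=R^2/(2N)\}$ we have $\varphi\ge\varepsilon\underline\varphi$ for some $\varepsilon>0$.

For $\delta>0$, the strict supersolution $\varphi+\delta/\hat P-\varepsilon\underline\varphi$ tends to $+\infty$ at the free boundary. It is therefore non-negative in $\Omega$. Letting $\delta\to0$ gives $\varphi\ge c'>0$ in the positivity set near $z_1$.

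This means that $\hat V$ is non-increasing in the direction $e+(c',0)$ there. But the open ray from $z_1$ in this direction lies in $\{\hat V>0\}$, while $\hat V(z_1)=0$. This contradiction proves the claim.

The time slices of $\{\hat P>0\}$ are connected. Indeed, $\hat T(y-sy_1)\le\hat T(y)-s\hat T(y_1)$ for $s\ge0$, so two points of a slice can be moved far in the direction $-y_1$ and then joined by a segment. By the strong maximum principle, $\varphi=0$ at all times up to that of its zero. Letting $\lambda\to\infty$, with $R\le1$, gives $\partial_e\hat V\equiv0$.

Thus $\hat V(-e)=0$, which forces $\hat T(-y_1)=-\hat T(y_1)$. This holds for almost every $y_1$ in the non-empty open set $\{\hat T>0\}$. For a concave one-homogeneous function, the points with this property form a subspace on which the function is linear. Hence $\hat T$ is linear, and Step 1 applies. ∎

## 6. Proofs of Theorem 2.3 and Corollary 2.4

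We write $\tau(y,R)=\operatorname{osc}_{B_R(y)}T$. The dimension estimate rests on a weighted covering. The weight accounts for regions that the front crosses almost instantly, where many balls may be needed.

**Lemma 6.1.** *There is $C_d$, depending only on $d$, with the following property. Let $K\subset D$ be compact, $\theta\in(0,\frac1{10})$ and $\varepsilon>0$. Then there is $R_0>0$ such that, for $y_0\in K$ and $R\le R_0$, the set $\Sigma\cap B_R(y_0)$ is covered by balls $B_{\theta R}(y_i)$ with centres in this set and*
$$\sum_i\tau(y_i,4\theta R)^\varepsilon\le C_d\,\theta^{1-d}\,\tau(y_0,4R)^\varepsilon .$$

*Proof.* Suppose that this fails for $y_j\in K$ and $R_j\to0$. The functions
$$T_j=\frac{T(y_j+R_j\,\cdot)-T(y_j)}{\tau(y_j,4R_j)}$$
have oscillation one on $B_4$ and are locally equicontinuous by (3.5). Along a subsequence, $y_j$ converges and $T_j\to\tilde T$ locally uniformly in $B_4$. By (2.1), $\tilde T$ is concave, so the set $S$ of its maximum points is convex.

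Let $y_j'\in B_1$ correspond to points of $\Sigma$, and suppose that $y_j'\to y'$. We claim that $y'\in S$. Choose $s_j\to0$ so slowly that
$$|y_j'-y'|+\|T_j-\tilde T\|_{L^\infty(B_3)}=o(s_j).$$
Then $(T_j(y_j'+s_j\,\cdot)-T_j(y'_j))/s_j$ converges locally uniformly to the directional derivative of $\tilde T$ at $y'$. This limit is concave and one-homogeneous. If $y'\notin S$, it is positive somewhere, and Proposition 5.4 shows that $y_j'$ corresponds to a regular point for large $j$. This proves the claim.

So for large $j$ all rescaled singular points in $B_1$ lie within distance $\theta$ of $S$. Choose a maximal $\theta$-separated set of them, and split it into two groups.

* The points within distance $4\theta$ of $\partial S$ number at most $C\theta^{1-d}$ with $C=C(d)$, because $S$ is convex. Each has $\operatorname{osc}_{B_{4\theta}}T_j\le1$.
* The remaining points number at most $C\theta^{-d}$. Their balls of radius $4\theta$ lie in $S$, so the oscillation of $T_j$ on them tends to zero as $j\to\infty$.

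The asserted bound therefore holds for large $j$, with $C_d=C+1$. This is a contradiction. ∎

*Proof of Theorem 2.3.* (i) By Theorem 2.2 and [CS, Theorem 2.1.10, Proposition 3.3.1, Theorem 3.3.6], the set $D^+T(y)$ is non-empty, compact and convex. Locally uniformly in $y\in D$,
$$T(y')\le T(y)+\xi\cdot(y'-y)+C|y'-y|^{1+\gamma}\qquad\text{for }\xi\in D^+T(y). \tag{6.1}$$
Moreover, as $r\to0$,
$$\frac{T(y+rh)-T(y)}{r}\to\min_{\xi\in D^+T(y)}\xi\cdot h$$
locally uniformly in $h$. If $0\notin D^+T(y)$, this limit is positive somewhere. Then $y$ is regular by Propositions 5.4 and 5.2. Conversely, at a regular point $D^+T(y)=\{\nabla T(y)\}$ does not contain $0$.

(ii) By the proof of (i), Proposition 5.2 applies at $y$. Since $p(t,\phi_t(\cdot))=J^{1-m}P(t,\cdot)$, the regularity statements follow. On the free boundary $P=0$, so
$$(D\phi_t)^{-1}(\nabla p)\circ\phi_t=a\nabla P .$$
Thus (2.2) is the same as (5.3).

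The vector field $Z(y')=-(a\nabla P)(T(y'),y')$ is $C^\gamma$ near $y$ and satisfies $Z\cdot\nabla T=1$. Let $Y$ be a solution of $\dot Y_s=Z(Y_s)$ with $Y_t=y$. Then $T(Y_s)=s$, so $X_s=\phi_s(Y_s)\in\Gamma_s$. Finally,
$$Y_{s+h}=Y_s+hZ(Y_s)+O(|h|^{1+\gamma})=\phi_s^{-1}\big(X_s-h\nabla p(s,X_s)\big)+O(|h|^{1+\gamma}).$$
Applying $\phi_{s+h}$ gives (2.3).

(iii) Fix a compact $K\subset D$ and $\varepsilon>0$, and choose $\theta$ with $C_d\le\theta^{-\varepsilon}$. We apply Lemma 6.1 repeatedly on a compact neighbourhood of $K$, starting from a finite cover of $\Sigma\cap K$ by balls of a small radius $R$.

For $r=\theta^nR$ we obtain a cover of $\Sigma\cap K$ by balls $B_r(y_i)$, with $y_i\in\Sigma$ and
$$\sum_i\tau(y_i,4r)^\varepsilon\le Cr^{1-d-\varepsilon}.$$
By (3.5), $\tau(y_i,4r)\ge cr^2$. The number of balls is therefore at most $Cr^{1-d-3\varepsilon}$, and $\dim\Sigma\le d-1$.

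By (i), we may take $\xi=0$ in (6.1) at every point of $\Sigma$. Hence
$$|T(y)-T(y')|\le C|y-y'|^{1+\gamma}\qquad\text{for nearby }y,y'\in\Sigma .$$
So $T$ maps each set $\Sigma\cap B_r(y_i)$ into an interval of length $Cr^{1+\gamma}$. This gives $\dim T(\Sigma)\le(d-1)/(1+\gamma)$, and $T(\Sigma)=\{t:\Sigma_t\ne\emptyset\}$.

Let $n_r(t)$ be the number of these intervals that contain $t$. Then
$$\int n_r(t)\,\mathrm dt\le Cr^{2+\gamma-d-3\varepsilon}.$$
Summing over $r=\theta^nR$, we find that $\sum_r r^{d-2-\gamma+4\varepsilon}n_r(t)<\infty$ for almost every $t$. The set $\Sigma\cap K\cap\{T=t\}$ is covered by $n_r(t)$ balls of radius $r$, and $\phi_t$ is Lipschitz. Letting $\varepsilon\to0$ and exhausting $D$ by compact sets gives $\dim\Sigma_t\le d-2-\gamma$ for almost every $t$ when $d\geq3$. ∎

*Proof of Corollary 2.4.* For $d=2$, Theorem 2.3(iii) shows that $\Sigma_t=\emptyset$ outside a set of times of dimension at most $1/(1+\gamma)$. At all other times, Theorem 2.3(ii) applies at every point of $\Gamma_t$. ∎

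## Appendix A. Approximation by classical solutions

*Proof of Proposition 3.1.* Choose smooth functions $u_0^n>0$ with $u_0^n\to u_0$ in $L^1(\mathbb T^d)$.

*Step 1: classical solutions.* Fix a realization of $\phi$ and a finite time horizon $t_*$. As long as its solution is bounded above and away from zero, (3.1) is uniformly parabolic with Hölder coefficients. It therefore has a unique local classical solution $\rho^n$ with initial value $u_0^n$ [LSU, Chapter V]. This solution conserves mass. By (3.2), the spatial minimum of its pressure $P^n$ satisfies $\partial_tP^n\ge-C(P^n)^2$, so it stays positive.

Let $t_1\le t_*$ lie in the interval of existence, and let $tP^n$ attain its maximum over $[0,t_1]\times\mathbb T^d$ at $(t,y)$. Then $P^n\le2P^n(t,y)$ on $[t/2,t]\times\mathbb T^d$. Fix a small radius $s$.

If $tP^n(t,y)\ge2s^2$, apply (H1) with spatial scale $s$ and time scale $s^2/(2P^n(t,y))$. This gives $P^n(t,\cdot)\ge P^n(t,y)/2$ on $B_{cs}(y)$. Conservation of mass then bounds $P^n(t,y)$. In either case
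$$P^n(t,\cdot)\le C/t,$$
with $C$ independent of $n$ and $t_1$. So $\rho^n$ exists for all times. By (H1), the sequence $(\rho^n)$ is locally bounded and equicontinuous in $(0,\infty)\times\mathbb T^d$. By uniqueness, each $\rho^n$ is adapted.

*Step 2: identification.* Put $u^n=(\rho^n/J)\circ\phi^{-1}$. For smooth $\chi$,
$$\int u^n(t)\chi\,\mathrm dx=\int\rho^n(t,y)\chi(\phi_t(y))\,\mathrm dy .$$
Since $\rho^n$ is $C^1$ in time, Itô's formula and (3.1) give
$$\mathrm d\int u^n\chi=\int(u^n)^m\Delta\chi\;\mathrm dt+\sum_k\Big(\int u^n\psi_k\nabla\chi\Big)\circ\mathrm d\beta_k .$$
Thus $u^n$ solves (sPME). It is positive, and it is continuous together with two spatial derivatives, so the equation holds pointwise in $x$. Itô's formula then yields the kinetic formulation, with kinetic measure $m\,\delta(v-u^n)v^{m-1}|\nabla u^n|^2$.

Itô's formula for $\int(u^n)^2$, a stopping argument and Gronwall's lemma give
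$$\sup_{t\le t_*}\mathbb E\int(u^n(t))^2+\mathbb E\int_0^{t_*}\!\!\int(u^n)^{m-1}|\nabla u^n|^2<\infty .$$
This implies the integrability conditions in [SU, Definition 2.2]. Hence $u^n$ is the kinetic solution with initial value $u_0^n$.

By the pathwise $L^1$-contraction [FG, Theorem 4.6], almost surely
$$\sup_{t\le t_*}\|\rho^n(t)-\rho(t)\|_{L^1}=\sup_{t\le t_*}\|u^n(t)-u(t)\|_{L^1}\le\|u_0^n-u_0\|_{L^1}\to0 .$$
By Step 1, the convergence is locally uniform for $t>0$. ∎
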